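\documentclass[a4paper,10pt]{amsart}
\usepackage[left=2.5cm,right=2.5cm,top=3cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{question}{Question}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\fh}{\mathfrak h}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\ac}{\mathrm{ac}}
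\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Heegner points and rank growth at supercuspidal primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve without complex multiplication which is supercuspidal at a prime $p\geq5$. For every imaginary quadratic field in which $p$ splits, we prove that the rank of $E$ is bounded in all $\Z_p$-extensions but the anticyclotomic one, as Mazur's growth number conjecture predicts. Under mild conditions, Heegner points generate the Mordell--Weil group over the whole $\Z_p^2$-extension up to finite rank. We also prove that $E(F(\mu_{p^\infty}))$ is finitely generated for every number field $F$ in which $p$ is inert. Nothing is assumed about Selmer groups, $p$-adic heights or $L$-values.
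\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this article is to decide how much of the Mordell--Weil group of an elliptic curve is explained by Heegner points, in towers ramified at a prime of supercuspidal reduction.

Consider for instance the curve $E: y^2=x^3+5x+5$, which is supercuspidal at $p=5$, and the field $K=\Q(i)$. Longo, Rotger and de Vera-Piquero \cite{LRV} showed that additive reduction is no obstacle to the construction of Heegner points: up to restrictions at $2$ and $3$, these exist over ring class fields whenever root numbers call for them. They proposed to go on to the Iwasawa theory of such points. Now the Heegner points of $5$-power conductor contribute to only one of the uncountably many $\Z_5$-extensions of $K$, the anticyclotomic one. In the others one expects the rank to be bounded, but the usual tools, a control theorem and a bounded $p$-adic $L$-function, are missing at a supercuspidal prime. So the following question is the natural complement to the existence problem of \cite{LRV}.

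\begin{question}
Are Heegner points the only source of unbounded rank in such towers?
\end{question}

Two conjectures of Mazur predict that they are. The \emph{growth number conjecture} \cite[\S18]{Maz83} says that the rank of $E$ is bounded in each $\Z_p$-extension of an imaginary quadratic field $K$, except in the anticyclotomic one $K^{\ac}$ when the root number $\varepsilon(E/K)$ is $-1$. The older conjecture \cite{Maz72} says that the Mordell--Weil group is finitely generated over the cyclotomic $\Z_p$-extension of any number field. Mazur stated both for good ordinary $p$, a case about which we prove nothing. We consider the same assertions at supercuspidal primes.

Throughout, $E/\Q$ is an elliptic curve of conductor $N$ without complex multiplication, and $p\geq5$ is a prime at which $E$ is supercuspidal. Equivalently, $E$ has potentially good reduction at $p$, and the order $e$ of the image of inertia on an $\ell$-adic Tate module ($\ell\ne p$) does not divide $p-1$. Then $e\in\{3,4,6\}$ and $e\mid p+1$.

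\begin{ThmA}
Let $K$ be an imaginary quadratic field in which $p$ splits, and let $\widetilde K$ be its $\Z_p^2$-extension.
\begin{enumerate}
\item The group $E(K_\infty)$ is finitely generated for every $\Z_p$-extension $K_\infty\neq K^{\ac}$ of $K$.
\item If $p\nmid h_K$, then $E(\widetilde K)/E(K^{\ac})$ has finite rank.
\item Suppose that $p\nmid h_K$ and that $N$ is prime to the discriminant of $K$. If $\varepsilon(E/K)=+1$, then $E(\widetilde K)$ is finitely generated. If $\varepsilon(E/K)=-1$, then traces of Heegner points span a subspace of finite codimension in $E(\widetilde K)\otimes\Q$, and the rank of $E$ over the $(\Z/p^n\Z)^2$-layer of $\widetilde K/K$ is $p^n+O(1)$.
\end{enumerate}
\end{ThmA}

\begin{ThmB}
Let $\rho$ be an irreducible Artin representation of $G_\Q$, unramified at $p$, such that $\rho(\mathrm{Frob}_p)$ has an eigenvalue of multiplicity one. Then $\rho\otimes\chi$ occurs in $E(\bar\Q)\otimes\bar\Q$ for only finitely many Dirichlet characters $\chi$ of $p$-power conductor.

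In particular, $E(F(\mu_{p^\infty}))$ is finitely generated if $p$ is inert in the number field $F$, and more generally if $F$ is a finite abelian extension, unramified above $p$, of a number field in which $p$ is inert.
\end{ThmB}

Theorem B covers all ring class fields of conductor prime to $p$ of a quadratic field, real or imaginary, in which $p$ is inert. It puts no restriction on the degree or the Galois group of $F$. For example, it applies to the curve above and the $S_5$-quintic field defined by $x^5-x-1$.

Both theorems come from local statements. For a character $\delta$ of finite order, the Bloch--Kato subspace is a line in the plane $H^1(\Q_p,V_pE\otimes\delta)$, and we study how this line moves with $\delta$. Section 1 sets up the relevant $(\varphi,\Gamma)$-modules. The proof then has three steps.

In Section 2 we work near the boundary of weight space. There the Bloch--Kato line becomes the Hodge--Tate line of $V_pE$, which is transcendental. As a result, an algebraic relation between Bloch--Kato lines which holds at infinitely many characters implies an identity of analytic functions on an annulus.

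In Section 3, the core of the article, we continue these functions into the interior of weight space. They are series of simple fractions whose poles are rational numbers, dense in $\Z_p$. The position of the poles detects the direction of a $\Z_p$-extension up to sign (Theorem \ref{two}). The residues separate unramified twists, and prove that their Bloch--Kato lines are algebraically independent (Theorem \ref{many}). This is the step that needs $p$ to be supercuspidal.

In Section 4 we show, by global duality and the $p$-adic analytic subgroup theorem, that unbounded rank would produce such a relation.

We end with some comments on earlier work. Finite generation in cyclotomic towers of abelian fields is a theorem of Kato \cite{Kato} and Rohrlich \cite{Roh}. The results we know of for non-CM curves over non-abelian fields require information on a Selmer group or an $L$-value. The growth number conjecture has been established at good primes under hypotheses of this kind, mostly in rank at most one; see \cite{GHKL,KL,KMS,Lim}, and \cite{LS} for upper bounds in $\widetilde K$. At additive primes, anticyclotomic Iwasawa theory has been developed for potentially ordinary curves \cite{LN} and for CM curves \cite{BKNO}. As for the methods, the transform of \S\ref{sec:mellin} is an overconvergent form of Colmez's change of variables \cite{Col}, and is close to the construction of $p$-adic $L$-functions near the boundary by Rodrigues Jacinto \cite{RJ}. Corollary \ref{generic} is in the spirit of the theorems of Perrin-Riou and Berger on universal norms \cite{Ber05}. The use of residues in \S\ref{sec:many} is modelled on that of Stokes matrices in Ramis's density theorem. The non-vanishing of logarithms in \S\ref{sec:global} is of the kind studied in \cite{BSW}.

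\section{Supercuspidal $(\varphi,\Gamma)$-modules}

Fix embeddings $\bar\Q\subset\bar\Q_p\subset\C_p$, and normalize the valuation by $v(p)=1$. Coefficients lie in a finite extension $L$ of $\Q_p$, enlarged when necessary, with integers $\cO$ and uniformizer $\varpi$. We identify $\Gamma=\Gal(\Q_p(\mu_{p^\infty})/\Q_p)$ with $\Z_p^\times$, write $\sigma_\gamma$ for the action of $\gamma\in\Gamma$, and put $\gamma_0=\exp(p)$.

\subsection{The local Galois representation}

Let $V=V_pE$, and let $\fh\subset\C_p\otimes V$ be the Hodge--Tate line isomorphic to $\C_p(1)$.

\begin{lemma}\label{open}
Inertia at $p$ has open image in $\GL(V)$. The line $\fh$ is not defined over any discretely valued subfield of $\C_p$.
\end{lemma}

\begin{proof}
The potential reduction $\bar E/\bar\F_p$ is supersingular. By Serre \cite{Ser67}, the image is open unless the endomorphism algebra of $E[p^\infty]$ over $\bar\Z_p$ is a quadratic field $\Q_p(\beta)$, where $\beta$ has trace zero. Suppose so, and view $\beta$ in $\mathcal B\otimes\Q_p$, where $\mathcal B=\End(\bar E)\otimes\Q$. The Weil group acts on $\bar E$ through $\mathcal B^\times$ and normalizes $\Q_p(\beta)$. Its image contains an element $\zeta$ of order $e$ and an element $\pi$ with $\pi\zeta\pi^{-1}=\zeta^{-1}$. Both conjugate $\beta$ to $\pm\beta$. Hence $\beta$ is proportional to $\zeta-\zeta^{-1}$ or, when $e=4$, possibly to $\pi$ or $\zeta\pi$. So we may take $\beta\in\mathcal B$. By the Serre--Tate theorem a multiple of $\beta$ lifts to $E$, contrary to our hypothesis.

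A discretely valued subfield of $\C_p$ lies in a finite extension of the completion of $\Q_p^{\nr}$, so it is fixed by an open subgroup of inertia. If $\fh$ were defined over it, this subgroup, acting on $V$ alone, would stabilize $\fh$.
\end{proof}

\subsection{The differential equation}

Let $\cR$ be the Robba ring over $L$ in the variable $T$, let $\cR^+$ be the ring of functions on the open unit disc, and let $\cE^\dagger\subset\cR$ be the field of bounded elements. Put $Y=1+T$ and $t=\log Y$, and write $|\cdot|_r$ for the Gauss norm at $v(T)=r$.

Let $D^\dagger$ be the overconvergent $(\varphi,\Gamma)$-module of $V\otimes L$, and $D_\rig=\cR\otimes D^\dagger$. We fix a basis of $D^\dagger$ coming from the lattice $T_pE$, and use it to extend $|\cdot|_r$ to $D_\rig$. Let $\Delta\subset D_\rig[1/t]$ be Berger's module $\mathbf N_{\mathrm{dR}}(V)\otimes L$ (see \cite{Ber08}). For large $n$, its completion along $\Phi_{p^n}(Y)=0$ is $L\otimes\Q_p(\mu_{p^n})[[t]]\otimes D_{\mathrm{dR}}(V)$. Since the Hodge--Tate weights are $0$ and $1$,
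\[
t\Delta\subset D_\rig\subset\Delta .
\]
The Lie algebra of $\Gamma$ acts by $t\partial$, where $\partial$ is a connection on $\Delta$ over $Y\,d/dT$.

\begin{lemma}\label{basis}
There are a number $a\in\frac1e\Z\smallsetminus\Z$, a constant $c_0\in L^\times$, a character $\nu_0:\Gamma\to\Q_p^\times$ with $\nu_0(\gamma_0)=\gamma_0^a$, and a basis $v_+,v_-$ of $\Delta$ such that
\[
\sigma_\gamma v_\pm=\nu_0(\gamma)^{\pm1}\Big(\frac{\sigma_\gamma T}{\gamma T}\Big)^{\pm a}v_\pm,\qquad
\varphi v_\pm=c_0T^{\pm(p+1)a}\Big(\frac{\varphi T}{T^p}\Big)^{\pm a}v_\mp,\qquad
\partial v_\pm=\pm a\frac YT v_\pm .
\]
The two sets of characters $\Sigma_\pm=\{\gamma\mapsto\nu_0(\gamma)^{\pm1}\gamma^j: j\in\Z\}$ are disjoint.
\end{lemma}

\begin{proof}
Inertia acts on the $\Q_p^{\nr}$-vector space $D_{\mathrm{pst}}(V)$ through $\tau\oplus\tau^{-1}$, with $\tau$ tame of order $e$. The semilinear action of $G_{\Q_p}$ preserves the two eigenlines, while $\varphi$ exchanges them because $\tau^p=\tau^{-1}$. By \cite{Ber08}, $\mathbf N_{\mathrm{dR}}(V)$ is obtained by tensoring $D_{\mathrm{pst}}(V)$ with the Robba ring of a field of good reduction and taking invariants under $G_{\Q_p(\mu_{p^\infty})}$. That ring lies in the extension generated by $T^{1/e}$ and unramified constants. So there is a basis $v_\pm=T^{\pm a}d_\pm$, with $d_\pm$ in the two eigenlines. The denominator of $a$ is the order of $\tau$ on the inertia group of $\Q_p(\mu_{p^\infty})$, namely $e/\gcd(e,p-1)>1$.

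The formulas follow, since the $d_\pm$ are horizontal; we rescale $v_-$ to get the same constant $c_0$ for both signs. If $\Sigma_+$ met $\Sigma_-$, then $2a$ would be an integer and $v_+\otimes(T^{2a}v_-)^{-1}=d_+\otimes d_-^{-1}$ would be Galois invariant. This is false, as $\tau^2\neq1$.
\end{proof}

Put $\Delta_\pm=\cR v_\pm$, and let $J$ act on $\Delta_\pm$ by $\pm1$. It commutes with $\Gamma$ and $\partial$, and anticommutes with $\varphi$ and with its left inverse $\psi$. Let $\Delta^\circ=\Delta_+^\circ\oplus\Delta_-^\circ$ be the space of elements whose coordinates in the basis $v_\pm$ converge on $0<v(T)<p/(p-1)$. The matrix of $\varphi$ is analytic and invertible on $0<v(T)<1/(p-1)$. Hence, for $r\leq1/(p-1)$, the operator $\psi$ maps sections on $0<v(T)<r$ continuously to sections on $0<v(T)<pr$. In particular it preserves $\Delta^\circ$.

\subsection{Iwasawa cohomology}\label{sec:iw}

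For a unit $\mu$, let $V(\mu)$ be the unramified twist of $V$ obtained by multiplying $\varphi$ by $\mu$. By Fontaine's theorem its Iwasawa cohomology is $(D^\dagger)^{\psi=\mu}$ (see \cite{CC}). We write characters of $G_{\Q_p}$ as pairs $\delta=(\chi,\mu)$, with $\chi$ a character of $\Gamma$, in such a way that $V\otimes\delta=V(\mu)\otimes\chi^{-1}$. Put $H(\delta)=H^1(\Q_p,V\otimes\delta)$. As $V$ is absolutely irreducible, $H^0$ and $H^2$ vanish. So $H(\delta)$ has dimension $2$, and it is the space of $\chi$-coinvariants of $(D^\dagger)^{\psi=\mu}$.

If $\delta$ has finite order, the Bloch--Kato subspace $H_f(\delta)$ is a line, equal to the kernel of the dual exponential. The reciprocity law of Cherbonnier--Colmez \cite[Th.~IV.2.1]{CC} gives the following test. Let $z\in(D^\dagger)^{\psi=\mu}$, and let $n$ be so large that $z$ converges at the primitive $p^n$-th roots of unity and the conductor of $\chi$ divides $p^n$. Then
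\begin{equation}\label{CC}
z\text{ maps into }H_f(\delta)\iff\text{the $\chi$-component of $z$ in $\Delta/\Phi_{p^n}(Y)$ is zero.}
\end{equation}

Fix a residue class $i$ modulo $p-1$ and a unit $\mu_0$. Consider the characters $(\chi,\mu)$ such that $\chi$ is the $i$-th power on roots of unity, $\chi(\gamma_0)=1+T$ and $\mu=\mu_0(1+U)$. They form a family over $\cO[[T,U]]$. (The two uses of the letter $T$ will be reconciled in \S\ref{sec:mellin}.) The \emph{weight} of $\chi$ is $\kappa=\log\chi(\gamma_0)/p$. By the vanishing of $H^0$ and $H^2$, the $H^1$ of $T_pE$ twisted by this family becomes projective of rank $2$ after inverting $p$, with fibres $H(\delta)$. Fontaine's theorem, applied modulo each power of $U$, writes its elements as series $z=\sum z^{(k)}U^k$ with coefficients in the \'etale $(\varphi,\Gamma)$-module of $T_pE\otimes\cO$, satisfying $\psi z=\mu_0(1+U)z$.

\begin{lemma}\label{bounded}
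There is $r_0>0$ such that $|z^{(k)}|_r$ is bounded uniformly in $k$ and $0<r\leq r_0$. The $z^{(k)}$ also form a bounded subset of $\Delta^\circ$.
\end{lemma}

\begin{proof}
For small $r_0$ there is $C>1$ such that $|\psi y|_{r_0}\leq C|y|_{r_0/p}\leq C|y|_{r_0}^{1/p}$ for integral $y$, the second inequality by convexity. So high powers of $\psi$ send any integral $y$ with $|y|_{r_0}<\infty$ into the $p$-adically closed module of integral elements with $|\cdot|_{r_0}\leq C^2$. Such $y$ are $p$-adically dense. For every $m$, the element $z^{(k)}$ is $\psi^m$ of an $\cO$-linear combination of $z^{(0)},\dots,z^{(k)}$, so it lies in this module. The last assertion follows by applying a fixed power of $\psi$.
\end{proof}

\begin{defn}
A \emph{frame} at a character $\delta_0$ is a pair $z_1,z_2$ of classes as above which specializes to a basis of $H(\delta_0)$, together with a similar pair $z_1',z_2'$ for the inverse family. Both pairs are then bases on a Zariski neighbourhood of $\delta_0$. For $\delta$ of finite order in this neighbourhood, $\lambda(\delta)$ denotes a non-zero row vector whose kernel is $H_f(\delta)$ in the basis $z_1,z_2$.

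A \emph{line of slope $s$} is a family of characters $\delta(Z)$, $|Z-1|<1$, given by
\[
\chi(\gamma_0)=\xi Z^s,\qquad\mu=\mu_0Z^u,
\]
where $s,u\in\Z_p$, $\xi\in\mu_{p^\infty}$ and $\mu_0$ is a root of unity. A line is always equipped with a frame at $\delta(1)$.
\end{defn}

\section{The boundary of weight space}

\subsection{The Mellin transform}\label{sec:mellin}

Let $\mathbf e_i$ be the idempotent of $\Z_p[\mu_{p-1}]\subset\Z_p[\Gamma]$ attached to $i$.

\begin{prop}\label{mellin}
There is a topological isomorphism $\mathbf e_i\Delta^{\psi=0}\to\Delta$ whose composite $\cM=\cM_i:\Delta\to\Delta$ with the projector $\mathbf e_i(1-\varphi\psi)$ has the following properties.
\begin{enumerate}
\item $\cM\sigma_{\gamma_0}=Y\cM$ and $\cM J=-J\cM$.
\item For small $r$, $\cM$ takes sections on $0<v(T)\leq r$ to sections on $0<v(T)\leq pr$. It preserves $D_\rig$, and $|\cM z|_{pr}\leq C|z|_r$ with $C$ independent of $r$.
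\item Suppose that $\chi$ has conductor exactly $p^n$, with $n$ large, and that $z$ converges at the primitive $p^n$-th roots of unity. The $\chi$-component of $z$ in $\Delta/\Phi_{p^n}(Y)$ is zero if and only if $\cM z$ is zero in the fibre of $\Delta$ at $Y=\chi(\gamma_0)$.
\end{enumerate}
\end{prop}

\begin{proof}
Projection identifies $\mathbf e_i\Delta^{\psi=0}$ with $Y\varphi(\Delta)$. We think of this as a space of measures on $1+p\Z_p$, and push them forward by $\ell(X)=\log(X)/p$.

For an affine map $\alpha(X)=l+p^kuX$, with $l\in\Z_p$, $k\geq0$ and $u\in\Z_p^\times$, put $\alpha_*=Y^l\varphi^k\sigma_u$. Then
\begin{equation}\label{affine}
(\alpha\beta)_*=\alpha_*\beta_*,\qquad\partial\alpha_*=\alpha_*\alpha(\partial),\qquad\alpha_*t=p^ku\,t\alpha_* .
\end{equation}
Give $\Delta$ the norms $\|f_+v_++f_-v_-\|_r=\max_\pm p^{\mp ra}|f_\pm|_r$. The group $\Gamma$ acts by isometries, and $\|\varphi z\|_{r/p}=|c_0|\,\|z\|_r$. Fix $I=[r_1/p^2,r_1]$ with $r_1$ small, and let $R\geq1$ bound the operator norms of $t$ and $\partial$ for $r\in I$. Call $h\in\Q_p[[X]]$ \emph{small} if it converges on $|X|\leq R$ with sufficiently small supremum norm. For such $h$, define on sections over $v(T)\in I$
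\[
(X+h)_*=\sum_{j\geq0}\frac{t^jh(\partial)^j}{j!}.
\]
This is a bijective isometry commuting with $J$. It preserves $D_\rig$, because $t\Delta\subset D_\rig$. It obeys three rules.
\begin{itemize}
\item[(a)] $(X+h)_*(X+g)_*=((X+h)\circ(X+g))_*$. Indeed, as $[\partial,t]=1$, both sides are convergent series $\sum c_{jk}t^j\partial^k$. The symbol $\sum c_{jk}t^jX^k$ of $(X+h)_*$ is $\exp(th)$, and by Leibniz's rule that of the product is $\exp(th(X+g)+tg)$.
\item[(b)] If $h=l+cX$ is small, the two definitions agree, since $Y^l=\exp(lt)$ and $\sigma_{1+c}=\sum c^j\binom{t\partial}j=\sum c^jt^j\partial^j/j!$.
\item[(c)] $(X+h)_*\alpha_*=\alpha_*(\alpha^{-1}\circ(X+h)\circ\alpha)_*$ wherever both sides are defined, by \eqref{affine}.
\end{itemize}

Let $m$ be large, and let the affine maps $\alpha_k$ parametrize the balls of radius $p^{-m}$ in $1+p\Z_p$. A section of $Y\varphi(\Delta)$ over $p^{-m}I$ is uniquely $z=\sum\alpha_{k*}y_k$, with $y_k$ defined over $I$. Write $\ell\circ\alpha_k=\beta_k\circ(X+h_k)$ with $\beta_k$ affine and $h_k$ small, and set
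\[
\ell_*z=\sum\beta_{k*}(X+h_k)_*y_k .
\]
By (a) and (b) this is independent of the factorizations. By (c) it is independent of the $\alpha_k$, and the definitions for $m$ and $m+1$ agree on the overlap. The $\beta_k$ parametrize the balls of radius $p^{1-m}$ in $\Z_p$, so $\ell_*$ is an isomorphism onto the sections of $\Delta$ over $p^{1-m}I$. Gluing gives the required map. Part (1) follows from $\ell(\gamma_0X)=1+\ell(X)$, and from the fact that $\beta_{k*}$ contains one factor $\varphi$ fewer than $\alpha_{k*}$.

For $r\in I$, the basis $1,T,\dots,T^{p^m-1}$ of $\cR$ over $\varphi^m(\cR)$ is orthogonal for $|\cdot|_{r/p^m}$, with norms between $p^{-r}$ and $1$. Hence $\|z\|_{r/p^m}\asymp|c_0|^m\max\|y_k\|_r$ uniformly in $m$, which proves the estimate in (2) for the norms $\|\cdot\|$. In our basis of $D^\dagger$, the matrix of $\varphi$ and its inverse have norm $p^{O(r)}$ at radius $r$. Applying $\varphi^m$ to the change of basis over $I$, we get $\|\cdot\|_r\asymp|c_0|^m|\cdot|_r$ on $p^{-m}I$. This gives (2).

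In (3), work over an annulus $p^{-m}I$ containing the primitive $p^n$-th roots of unity. The image of $\varphi$ has zero $\chi$-component. So the $\chi$-coinvariants of $\Delta^{\psi=0}$ surject onto the $\chi$-component of $\Delta/\Phi_{p^n}(Y)$, which has dimension $2$. By (1), $\cM$ identifies these coinvariants with the fibre of $\Delta$ at $\chi(\gamma_0)$. The surjection is therefore bijective.
\end{proof}

\subsection{Duality}

Taking determinants in the basis $v_\pm$, put $[z,z']=\res(\det(\partial z,z')\,dt)$ for $z,z'\in\Delta$. The Weil pairing identifies $v_+\wedge v_-$ with a constant multiple of $t^{-1}$ in $\cR[1/t](1)$. So this symmetric form is, up to a constant, the usual residue pairing of $t\partial z$ with $z'$. It is $\Gamma$-invariant, and $[\varphi z,z']=[z,\psi z']$. Since $\cR$ is self-dual under the residue, we can define $\langle z,z'\rangle\in\cR$ by
\[
\res\big(f\langle z,z'\rangle\,dT\big)=[\cM^{-1}(f\cM z),z']\qquad(f\in\cR),
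\]
where $\cM^{-1}$ takes values in $\mathbf e_i\Delta^{\psi=0}$. Then
\begin{equation}\label{sesqui}
\langle z,z'\rangle=\mathbf b(\cM_iz,\cM_{-i}z')
\end{equation}
for a form $\mathbf b$ on $\Delta$ which is $\cR$-linear in the first variable and semilinear for $Y\mapsto Y^{-1}$ in the second.

Up to a unit, $\langle\ ,\,\rangle$ is $\kappa$ times the Iwasawa pairing. We use the known compatibility of the latter with Tate duality (\cite[Ch.~VI]{Col}, \cite[\S4.2]{KPX}): if $z\in(D^\dagger)^{\psi=\mu}$ and $z'\in(D^\dagger)^{\psi=1/\mu}$, then $\langle z,z'\rangle$ lies in $\cR^+$, and its value at $\chi$ is a non-zero constant times $\kappa$ times the Tate pairing of their images in $H(\delta)$ and $H(\delta^{-1})$.

Given a frame, let $A(T,U)$ be the matrix with columns $\cM z_1,\cM z_2$ in our basis of $D^\dagger$, and put
\[
B=(\langle z_k,z_l'\rangle)_{l,k},\qquad B^J=(\langle Jz_k,z_l'\rangle)_{l,k}.
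\]
Thus $B$ is invertible wherever $\kappa\neq0$ and the frame gives bases. By Lemma \ref{bounded} and Proposition \ref{mellin}, $A$ is analytic and bounded on a region $0<v(T)\leq r$, $|U|<1$. By \eqref{sesqui} we may choose $r$ so that $B$ and $B^J$ are analytic there as well, $A$ is invertible wherever $B$ is, and
\begin{equation}\label{BJ}
B^{-1}B^J=-A^{-1}JA .
\end{equation}
Here $J$ is viewed as a matrix over $\cR[1/t]$, of trace zero.

\subsection{Hodge lines}

For $\zeta\in\mu_{p^\infty}$ of large order, the \emph{Hodge line} at $\zeta$ is the kernel of $D_\rig\to\Delta$ on the fibres at $Y=\zeta$. Let $y_\zeta$ be a row vector of norm $1$ with this kernel. By \eqref{CC} and Proposition \ref{mellin}(3), we may take
\begin{equation}\label{lambda}
\lambda(\delta)=y_{\chi(\gamma_0)}A(\delta)
\end{equation}
whenever $\delta=(\chi,\mu)$ has finite order, $\chi$ has large conductor and $A(\delta)$ is invertible.

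\begin{lemma}\label{transport}
For a line of non-zero slope there is $\widetilde A\in\GL_2(\cE^\dagger)$, in the variable $Z-1$, such that $\lambda(\delta(\zeta))=y_\zeta\widetilde A(\zeta)$ up to a scalar for almost all $\zeta\in\mu_{p^\infty}$, and $B^{-1}B^J=\pm\widetilde A^{-1}J\widetilde A$ along the line.
\end{lemma}

\begin{proof}
The restriction of $A$ to the line lies in $\GL_2(\cE^\dagger)$, since $\det B$ does not vanish identically on it. Choose $m$ with $\xi^{p^m}=1$ and write $sp^m=p^k\gamma$ with $\gamma\in\Gamma$. By means of $\varphi^m$, the pullback of $D^\dagger$ along $Z\mapsto\xi Z^s$ is isomorphic to its pullback along $Z\mapsto Z^{sp^m}$. By means of $\varphi^k\sigma_\gamma$, this is isomorphic to $D^\dagger$. These isomorphisms respect $\Delta$, hence the Hodge lines, and respect $J$ up to sign. Now use \eqref{BJ} and \eqref{lambda}.
\end{proof}

Fix a non-principal ultrafilter on the natural numbers. Let $\mathbf C$ be the ring of bounded sequences in $\C_p$ modulo those tending to $0$ along it. This is a complete algebraically closed valued field containing $\C_p$. By Lemma \ref{open},
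\begin{equation}\label{transc}
\text{$\fh$ is transcendental over every discretely valued subfield of $\mathbf C$,}
\end{equation}
because a finite extension of such a field is again discretely valued.

\begin{lemma}\label{ultra}
Let $\zeta_j\in\mu_{p^\infty}$ have orders tending to infinity. Let $\Omega\subset\mathbf C$ be a complete discretely valued field containing the image of $\cE^\dagger$ under $f\mapsto(f(\zeta_j-1))_j$, and let $\Omega^{\nr}\subset\mathbf C$ be the completion of its maximal unramified extension. Then Fontaine's comparison isomorphism specializes to an isomorphism $\Omega^{\nr}\otimes D^\dagger\simeq\Omega^{\nr}\otimes V$. Over $\mathbf C$, it takes the limit of the Hodge lines at the $\zeta_j$ to $g\fh$, for some $g\in\GL(V)$.
\end{lemma}

\begin{proof}
The comparison matrix has entries in the field $\mathbf B^\dagger$ of overconvergent periods. The $p$-adic completion of $\mathbf B^\dagger$ is the completed maximal unramified extension of that of $\cE^\dagger$ (taken over $\Q_p$). Let $\zeta_j$ have order $p^{n_j}$, and choose $g_j\in G_{\Q_p}$ so that $\beta_j=\theta\circ\varphi^{-n_j}\circ g_j$ sends $Y$ to $\zeta_j$.

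If $x=\sum p^k[x_k]\in\mathbf B^\dagger$, then $v(x_k)$ is bounded below by an affine function of $k$, and the $k$-th term of $\beta_j(x)$ has valuation $k+v(x_k)/p^{n_j}$. So $(\beta_j)_j$ is an isometric embedding $\mathbf B^\dagger\to\mathbf C$ for the $p$-adic norm. Its image therefore lies in $\Omega^{\nr}$. Under $\theta\circ\varphi^{-n}$, the Hodge line becomes the image of $tB_{\mathrm{dR}}^+\otimes D_{\mathrm{dR}}(V)$ in $\C_p\otimes V$, which is $\fh$. Under $\beta_j$ it thus becomes $g_j^{-1}\fh$, with $g_j$ acting on $V$ alone. The $g_j$ converge along the ultrafilter, by compactness.
\end{proof}

Taking for $\Omega$ the completion of $\cE^\dagger$ and using \eqref{transc}, we obtain:

\begin{corol}\label{generic}
A non-zero homogeneous polynomial in two variables over $\cE^\dagger$, specialized at $Y=\zeta$, vanishes at $y_\zeta$ for only finitely many $\zeta\in\mu_{p^\infty}$.
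\end{corol}

\section{The interior of weight space}

\subsection{Series of simple fractions}

The characters in $\Sigma_\pm$ are $\Q_p$-valued, so those in the component $i$ are determined by their weights. Let $S_\pm$ be the set of these weights, and $S=S_+\cup S_-$. By Lemma \ref{basis}, $S_+$ and $S_-$ are disjoint cosets of $(p-1)\Z$ in $\frac1e\Z\smallsetminus\Z$. Each is dense in $\Z_p$. We write $|\cdot|_\infty$ for the real absolute value.

\begin{defn}
An element $f\in\cR$ is a \emph{Borel series} if
\[
f=f^++\sum_{\eta\in S}\frac{\Res_\eta f}{Y-\gamma_0^\eta},
\]
with $f^+\in\cR^+$ and constants $\Res_\eta f=O(q^{|\eta|_\infty})$ for some $q<1$. We put $\Res_\kappa f=0$ for $\kappa\notin S$.
\end{defn}

Such a series is analytic on the complement of the compact set $\gamma_0^{\Z_p}$ in the disc. This complement is connected, so identities between Borel series in $\cR$ persist on it. We say that $Y$ tends to a point $Y_0$ of a compact set \emph{non-tangentially} if $|Y-Y_0|$ equals the distance from $Y$ to the set. By dominated convergence, $(Y-\gamma_0^\kappa)f$ has non-tangential limit $\Res_\kappa f$ at $\gamma_0^\kappa$, for every $\kappa\in\Z_p$.

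If $\kappa\in\frac1e\Z$, then $|\kappa-\eta|\geq(e|\kappa-\eta|_\infty)^{-1}$ for $\eta\in S\smallsetminus\{\kappa\}$. Hence
\[
f[\kappa]=f^+\big|_{Y=\gamma_0^\kappa}+\sum_{\eta\neq\kappa}\frac{\Res_\eta f}{\gamma_0^\kappa-\gamma_0^\eta}
\]
converges, and it is the non-tangential limit of $f-\Res_\kappa f/(Y-\gamma_0^\kappa)$. In particular, polynomial identities over $\cR^+$ between Borel series pass to their values at integers $\kappa$. These values are not continuous in $\kappa$, and the next lemma measures the failure.

\begin{lemma}\label{jump}
Let $\kappa\in\Z$. For $n\geq1$, let $\eta_n\in S$ satisfy $\eta_n\equiv\kappa\bmod p^n$ and $p^n\leq\eta_n\leq p^{n+1}$. Let $k_n$ be integers such that $m_n=v(k_n-\eta_n)\to\infty$ and $0\leq k_n<p^{m_n+1}$. Then for every Borel series $f$,
\[
f[\eta_n]\longrightarrow f[\kappa]\qquad\text{and}\qquad f[k_n]-\frac{\Res_{\eta_n}f}{\gamma_0^{k_n}-\gamma_0^{\eta_n}}\longrightarrow f[\kappa].
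\]
\end{lemma}

\begin{proof}
By dominated convergence it suffices to show that $|\eta_n-\eta|$ and $|k_n-\eta|$ are $\gg|\eta|_\infty^{-1}$, uniformly in $n$ and $\eta\in S\smallsetminus\{\eta_n\}$. If $|\kappa-\eta|>p^{-n}$, then $|\eta_n-\eta|=|\kappa-\eta|\gg|\eta|_\infty^{-1}$. Otherwise $p^n\ll|\eta|_\infty$, so $|\eta_n-\eta|_\infty\ll|\eta|_\infty$, which gives the same bound. Likewise, either $|k_n-\eta|=|\eta_n-\eta|$, or $|\eta_n-\eta|\leq p^{-m_n}$. In the second case $p^{m_n}\ll|\eta|_\infty$, so $|k_n-\eta|_\infty\ll|\eta|_\infty$.
\end{proof}

\subsection{The inner annulus}

On the annulus $1/(p-1)<v(T)<p/(p-1)$ the function $t$ is a coordinate, and the action of $\Gamma$ can be diagonalized. For $\nu(\gamma)=\nu_0(\gamma)^{\pm1}\gamma^j$, of weight $\eta=j\pm a$, put $u_\nu=t^j(t/T)^{\pm a}v_\pm$. Then $\sigma_\gamma u_\nu=\nu(\gamma)u_\nu$ and $t\partial u_\nu=\eta u_\nu$. Every $z\in\Delta^\circ$ has a Laurent expansion on this annulus,
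\begin{equation}\label{laurent}
z=\sum_{\nu\in\Sigma_+\cup\Sigma_-}c_\nu(z)u_\nu,\qquad|c_\nu(z)|\leq p^{r\eta}\|z\|_r\quad\Big(\frac1{p-1}<r<\frac p{p-1}\Big).
\end{equation}
For $\nu\in\Sigma_\pm$, the form $c_\nu$ vanishes on $\Delta^\circ_\mp$, and $c_\nu\circ\psi$ vanishes on $\Delta_\pm^\circ$.

\begin{prop}\label{poles}
If $z,z'\in\Delta^\circ$, then $\langle z,z'\rangle$ is a Borel series. If $\eta\in S_\pm$ is the weight of $\nu$, then
\[
\Res_\eta\langle z,z'\rangle=\pm\eta\big(c_\nu(z)c_{\nu^{-1}}(z')-c_\nu(\psi z)c_{\nu^{-1}}(\psi z')\big).
\]
\end{prop}

\begin{proof}
Call the right-hand side $b_\eta$. Using two different radii in \eqref{laurent}, we see that it decays exponentially in $|\eta|_\infty$. The residue defining $[\ ,\,]$ may be computed on the inner annulus. There $[u_\nu,u_{\nu'}]$ is $\pm\eta$ if $\nu\nu'=1$, and zero otherwise. So for $n\geq0$,
\[
\res\big(Y^n\langle z,z'\rangle\,dT\big)=[\sigma_{\gamma_0}^n\mathbf e_iz,z']-[\sigma_{\gamma_0}^n\mathbf e_i\psi z,\psi z']=\sum_{\eta\in S}b_\eta\gamma_0^{n\eta}.
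\]
Thus $\langle z,z'\rangle-\sum b_\eta/(Y-\gamma_0^\eta)$ is orthogonal to all polynomials, and lies in $\cR^+$.
\end{proof}

\begin{lemma}\label{nonzero}
Let $\nu\in\Sigma_\pm$.
\begin{enumerate}
\item The form $c_\nu\circ\psi$ is non-zero on $\cR^+v_\mp$.
\item For every unit $\mu$, the form $c_\nu$ is non-zero on $(D^\dagger)^{\psi=\mu}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By symmetry we may take $\nu\in\Sigma_+$, of weight $\eta=j+a$. Put $h=(T/t)^at^{-j-1}$ and $\varphi v_+=gv_-$. Then
\[
c_\nu(\psi(fv_-))=\res\big(\psi(f/g)h\,dt\big)=\res\big(fg^{-1}\varphi(h)\,dt\big),
\]
the last residue being taken on $1/(p(p-1))<v(T)<1/(p-1)$. If this vanished for all $f\in\cR^+$, then $g^{-1}\varphi(h)$ would extend to the disc $v(T)>1/(p(p-1))$. But its $e$-th power is a constant multiple of $T^{-ea}t^{-e(\eta+1)}$, whose order at a primitive $p$-th root of unity is not divisible by $e$.

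(2) Work on the component of $\nu$. Choose a frame at $(\nu,\mu)$ and specialize it at $\mu$. As $\eta\neq0$, the matrix $B$ is invertible at $\nu$. Since $\Delta$ has rank $2$, \eqref{sesqui} gives, for $w,w'\in\Delta^\circ$,
\[
\langle w,w'\rangle=\sum_{k,l}\langle z_k,w'\rangle\,(B^{-1})_{kl}\,\langle w,z_l'\rangle .
\]
By (1), the pair $(c_\nu(w),c_\nu(\psi w))$ takes all values in $L^2$, and similarly for $\nu^{-1}$. Choose $w$ for which this pair is $(1,\mu)$, and $w'$ for which the pair attached to $\nu^{-1}$ is $(1,0)$. Then $\Res_\eta\langle w,w'\rangle\neq0$ and $\Res_\eta\langle w,z'_l\rangle=0$. If $c_\nu(z_1)=c_\nu(z_2)=0$, then also $\Res_\eta\langle z_k,w'\rangle=0$. The right-hand side would then have a finite non-tangential limit at $\eta$, and the left-hand side would not.
\end{proof}

\subsection{Relations between two lines}

\begin{thm}\label{two}
Let $\delta_1,\delta_2$ be lines with non-zero slopes $s_1,s_2$, and let $\Phi$ be a non-zero $2\times2$ matrix over $\cO[[Z-1]]$. Suppose that
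\[
\lambda(\delta_1(\zeta))\,\Phi(\zeta)\,\lambda(\delta_2(\zeta))^{\mathsf t}=0
\]
for infinitely many $\zeta\in\mu_{p^\infty}$. Then $\xi_2Z^{s_2}=(\xi_1Z^{s_1})^{\pm1}$.
\end{thm}

\begin{proof}
By Lemma \ref{transport} and Corollary \ref{generic}, the non-zero matrix $\Theta=\widetilde A_1\Phi\widetilde A_2^{\mathsf t}$ is alternating. So $\det\Phi\neq0$, and $J\Theta=-\Theta J^{\mathsf t}$ because $J$ has trace zero. Therefore
\begin{equation}\label{intertwine}
(B_1^{-1}B_1^J)\,\Phi=\pm\,\Phi\,(B_2^{-1}B_2^J)^{\mathsf t}
\end{equation}
near the boundary. We compare the poles of the two sides.

For any frame we have $\psi Jz_k=-\mu Jz_k$ and $\psi z_l'=\mu^{-1}z_l'$. So Proposition \ref{poles} gives, for each $U$,
\begin{equation}\label{resBJ}
\Res_\eta B^J=2\eta\,\big(c_\nu(z_k)c_{\nu^{-1}}(z'_l)\big)_{l,k}.
\end{equation}
By Lemma \ref{bounded}, these residues are bounded power series in $U$ whose norms decay exponentially. The matrices $B$ and $(B^J)^+$ are then analytic in $(T,U)$ near $|T|=1$ and contain no negative powers of $T$, so they are analytic on the bidisc. Since $c_\nu$ factors through the $\nu$-coinvariants, Lemma \ref{nonzero}(2) shows that \eqref{resBJ} is non-zero at every point $(\nu,\mu)$ where the frame gives bases.

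For $b=1,2$, let $S^{(b)}$ be the set $S$ for the component of $\delta_b$, and put
\[
\Pi_b=\{Z:\ \xi_bZ^{s_b}=\gamma_0^\eta\text{ for some }\eta\in S^{(b)}\}.
\]
Both sets lie in a compact subset of the disc, and \eqref{intertwine}, cleared of denominators, persists on its complement. The map $Z\mapsto\xi_bZ^{s_b}$ locally multiplies distances by a constant. Hence, as $Z$ tends non-tangentially to a point $Z_0$ of the compact set, $(Z-Z_0)B_b^J$ tends to a non-zero multiple of \eqref{resBJ} if $Z_0\in\Pi_b$, and to $0$ otherwise. At all but finitely many points of $\Pi_1\cup\Pi_2$, both frames give bases and $\Phi,B_1,B_2$ are invertible; note that the weights are non-zero there. So \eqref{intertwine} shows that $\Pi_1$ and $\Pi_2$ differ by a finite set.

Taking logarithms, $s_1^{-1}S^{(1)}$ and $s_2^{-1}S^{(2)}$ differ by a finite set. Thus $s_2/s_1$ is rational. Each $S^{(b)}$ is a disjoint union of two cosets of $(p-1)\Z$, so counting elements in long real intervals gives $s_2=\pm s_1$. Evaluating at a point of $\Pi_1\cap\Pi_2$, we find that the root of unity $\xi_2\xi_1^{\mp1}$ lies in $1+p\Z_p$. It is therefore $1$.
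\end{proof}

\subsection{Independence of unramified twists}\label{sec:many}

\begin{thm}\label{many}
Let $\mu_1,\dots,\mu_d$ be distinct roots of unity, and consider the lines $\delta_b=(\chi,\mu_b)$, where $\chi$ runs through one component of weight space. Let $P(X_1,\dots,X_d)$ be a non-zero polynomial over $\cO[[T]]$ in $d$ row vectors of length $2$, homogeneous in each. Then
\[
P\big(\chi;\lambda(\chi,\mu_1),\dots,\lambda(\chi,\mu_d)\big)\neq0
\]
for all but finitely many $\chi$ of finite order.
\end{thm}

\begin{proof}
Suppose not. Let $z_{b1},z_{b2}\in(D^\dagger)^{\psi=\mu_b}$ come from the frame of $\delta_b$. By \eqref{lambda} and Corollary \ref{generic}, $P(yA_1,\dots,yA_d)$ vanishes identically in $y$. For $w\in\Delta^\circ$, put $X_b(w)=(\langle z_{b1},w\rangle,\langle z_{b2},w\rangle)$. By \eqref{sesqui}, $X_b(w)=yA_b$ for a row $y$ over $\cR$ independent of $b$. Hence
\begin{equation}\label{rel}
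P\big(\kappa;X_1(w)[\kappa],\dots,X_d(w)[\kappa]\big)=0\qquad(w\in\Delta^\circ,\ \kappa\in\Z),
\end{equation}
where the coefficients of $P$ are evaluated at $Y=\gamma_0^\kappa$. Fix an integer $\kappa_0\neq0$ at which $P$ is non-zero and all the frames give bases.

\smallskip\noindent\emph{Step 1: choice of two sections.}
As $\Delta_\pm$ has rank one, \eqref{sesqui} gives
\begin{equation}\label{minor}
\langle z,w\rangle\langle\tilde z,\tilde w\rangle=\langle z,\tilde w\rangle\langle\tilde z,w\rangle
\end{equation}
whenever $w,\tilde w$ both lie in $\Delta_+$ or both lie in $\Delta_-$. The continuous linear map $w\mapsto X_b(w)[\kappa_0]$ from $\Delta^\circ$ to $L^2$ is surjective, by Tate duality. By \eqref{minor} it sends $\Delta_+^\circ$ and $\Delta_-^\circ$ into lines, hence onto two distinct lines. Laurent polynomials are dense in $\Delta^\circ$, so for large $M$ all these maps are non-zero on the Fr\'echet spaces $T^{-M}\cR^+v_\pm$. By Lemma \ref{nonzero}(1) and Baire's theorem, there are $w_\pm\in T^{-M}\cR^+v_\pm$ such that
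\[
X_b(w_\pm)[\kappa_0]\neq0\ \text{ for all }b,\qquad c_\nu(\psi w_\pm)\neq0\ \text{ for all }\nu\in\Sigma_\mp .
\]
Let $G_b$ be the matrix with first row $X_b(w_-)$ and second row $X_b(w_+)$. Let $\mathcal Z$ be the set of integers $\kappa$ at which all the $G_b[\kappa]$ are invertible. It contains $\kappa_0$.

\smallskip\noindent\emph{Step 2: the residues of $G_b$.}
Let $\eta\in S_+$ be the weight of $\nu$, and suppose that $\eta$ is large and positive. Then $c_{\nu^{-1}}(w_-)=0$, because $w_-$ is meromorphic at $T=0$. For $z\in\Delta^\circ$ and $\tilde w\in\Delta_-^\circ$, Proposition \ref{poles} gives
\[
\Res_\eta\langle z,\tilde w\rangle=\eta\,c_{\nu^{-1}}(\tilde w)\,c_\nu(z),\qquad
\Res_\eta\langle z,w_-\rangle=0,\qquad
\Res_\eta\langle z,w_+\rangle=\beta_\eta\,c_\nu(\psi z),
\]
with $\beta_\eta=-\eta\,c_{\nu^{-1}}(\psi w_+)\neq0$. Take residues in \eqref{minor}, with $w=w_-$ and $c_\nu(\tilde z)=c_{\nu^{-1}}(\tilde w)=1$. We get $\langle z,w_-\rangle[\eta]=\alpha_\eta c_\nu(z)$, with $\alpha_\eta$ independent of $z$. Since $\psi z_{bk}=\mu_bz_{bk}$, we conclude that if $\alpha_\eta\neq0$ then
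\begin{equation}\label{stokes}
\Res_\eta X_b(w_-)=0,\qquad\Res_\eta X_b(w_+)=\theta_\eta\,\mu_b\,X_b(w_-)[\eta],
\end{equation}
where $\theta_\eta=\beta_\eta/\alpha_\eta$ is non-zero and independent of $b$.

\smallskip\noindent\emph{Step 3: limits at integers.}
Let $\kappa\in\mathcal Z$, and choose $\eta_n\in S_+$ as in Lemma \ref{jump}. Then $X_b(w_-)[\eta_n]$ tends to $X_b(w_-)[\kappa]\neq0$. So \eqref{stokes} applies for large $n$, and $\theta_{\eta_n}\to0$. Fix an integer $m$, and choose $k_n$ as in Lemma \ref{jump} with $m_n=\lfloor v(\theta_{\eta_n})\rfloor+m$. Along a subsequence, $\theta_{\eta_n}/(\gamma_0^{k_n}-\gamma_0^{\eta_n})$ converges to some $x\in L$ with $-m-1\leq v(x)\leq-m$. By the lemma,
\[
G_b[k_n]\longrightarrow\begin{pmatrix}1&0\\\mu_bx&1\end{pmatrix}G_b[\kappa]\qquad(b=1,\dots,d).
\]
Moreover $k_n\to\kappa$ in $\Z_p$, and $k_n\in\mathcal Z$ for large $n$. As $m$ varies, infinitely many $x$ occur. Using $S_-$ instead, we obtain the same statement with upper triangular matrices.

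\smallskip\noindent\emph{Step 4: conclusion.}
Let $\mathcal I$ be the ideal of polynomials over $\cO[[T]][1/p]$, in the entries of $d$ matrices, which vanish at $(\kappa;G_1[\kappa],\dots,G_d[\kappa])$ for all $\kappa\in\mathcal Z$. Its stabilizer $\mathcal G$ in $\SL_2^d$, acting by left multiplication, is an algebraic subgroup. A polynomial in $x$ with infinitely many zeros is zero. So by Step 3 the Lie algebra of $\mathcal G$ contains $(\mu_b\mathsf e)_b$ and $(\mu_b\mathsf f)_b$, where $\mathsf e,\mathsf f$ are the standard nilpotent matrices. Taking brackets, it contains $(\mu_b^{2k+1}\mathsf e)_b$ and $(\mu_b^{2k+1}\mathsf f)_b$ for all $k\geq0$.

By Vandermonde's determinant, $\mathcal G$ therefore contains a product of copies of $\SL_2$, one for each value of $\mu_b^2$. If the value is taken by one index, the copy is the corresponding factor. If it is taken by two, the copy is $\{(g,jgj)\}$ with $j=\mathrm{diag}(1,-1)$. The points $(1:1)$ and $(1:-1)$ are distinct and $\SL_2$ is doubly transitive on $\PP^1$. Hence the $\mathcal G$-orbit of $((1:1),\dots,(1:1))$ is dense in $(\PP^1)^d$.

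By \eqref{rel} for $w=w_++w_-$, the polynomial $P((1,1)G_1,\dots,(1,1)G_d)$ lies in $\mathcal I$. It follows that $P(\kappa_0;X_1G_1[\kappa_0],\dots,X_dG_d[\kappa_0])=0$ for all $X_1,\dots,X_d$. This contradicts the choice of $\kappa_0$.
\end{proof}

\section{Applications}

\subsection{From points to relations}\label{sec:global}

\begin{lemma}\label{baker}
The map $E(\bar\Q)\otimes\bar\Q\to\bar\Q_p$, $Q\otimes c\mapsto c\log_E(Q)$, is injective.
\end{lemma}

\begin{proof}
The $p$-adic analytic subgroup theorem \cite{FP} says that an algebraic point of an abelian variety, whose logarithm is non-zero and lies in a subspace defined over $\bar\Q$, belongs to an algebraic subgroup with Lie algebra inside that subspace. So a $\bar\Q$-linear relation between the logarithms of independent points $Q_1,\dots,Q_n$ puts $(Q_1,\dots,Q_n)$ in a proper algebraic subgroup of $E^n$. This is impossible, as $\End(E_{\bar\Q})=\Z$.
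\end{proof}

Let $k$ be $\Q$ or an imaginary quadratic field in which $p$ splits. Let $\Lambda$ be the Iwasawa algebra over $\cO$ of a $\Z_p$- or $\Z_p^2$-extension of $k$, and let $W$ be an irreducible Artin representation of $G_k$. Assume that the restrictions of $W$ to the decomposition groups above $p$ are sums of characters. Twisting all these characters by the universal one gives $\Lambda$-valued characters $\delta_1,\dots,\delta_d$ of $G_{\Q_p}$, numbered in any order. Choose a frame for each at the trivial character of $\Lambda$.

\begin{prop}\label{global}
Let $\vartheta_j$ be a sequence of finite order characters of $\Lambda$ such that each non-zero element of $\Lambda$ is killed by only finitely many of them. Suppose that $W\otimes\vartheta_j$ occurs in $E(\bar\Q)\otimes\bar\Q$ for all $j$, and put $\lambda_{b,j}=\lambda(\delta_b(\vartheta_j))$. After passing to a subsequence, there is a polynomial $P(X_1,\dots,X_d)$ over $\Lambda$, homogeneous of degree $1$ in $X_1$ and of degree $0$ or $1$ in each other variable, such that for all $j$ the linear form
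\[
X_1\longmapsto P(\vartheta_j;X_1,\lambda_{2,j},\dots,\lambda_{d,j})
\]
is non-zero and vanishes at $\lambda_{1,j}$.
\end{prop}

\begin{proof}
We use Galois cohomology with ramification restricted to $p$, $\infty$ and the bad primes of $E$ and $W$. Put $H_j=H^1(k,V\otimes W\otimes\vartheta_j)$. Rational representations of finite groups are self-dual, so there are non-zero Galois invariant elements
\[
Q\in E(\bar\Q)\otimes W\otimes\vartheta_j,\qquad Q^*\in E(\bar\Q)\otimes W^\vee\otimes\vartheta_j^{-1}.
\]
Since $W$ is irreducible, their coordinates in any $\bar\Q$-basis of $W$ or $W^\vee$ are non-zero. By Lemma \ref{baker}, all $d$ local components of their Kummer classes are then non-zero. These components lie in the lines $H_f$.

Suppose that $h\in H_j$ has its local components $h_2,\dots,h_d$ in $H_f$. Pair $h$ with the class of $Q^*$, which is locally trivial away from $p$. By global reciprocity, $h_1$ is orthogonal to the first component of this class. Hence $h_1\in H_f$.

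The cohomology of the $\Lambda$-adic representation is computed by a perfect complex which commutes with specialization. So there are $\Lambda$-adic classes $h^{(1)},\dots,h^{(n)}$ which span $H_j$ for almost all $j$. After multiplying them by a non-zero element of $\Lambda$, their $b$-th local components are given in the frame by a $2\times n$ matrix $M_b$ over $\Lambda$. Let $R_j$ be the span of the rows $\lambda_{b,j}M_b(\vartheta_j)$ for $b\geq2$. We have just shown that $\lambda_{1,j}M_1(\vartheta_j)\in R_j$. The existence of $Q$ shows that some row of $M_1(\vartheta_j)$ is not in $R_j$.

Choose $I\subset\{2,\dots,d\}$ indexing a basis of $R_j$. A suitable maximal minor of the matrix with rows $X_bM_b$, $b\in\{1\}\cup I$, then has the required properties at $\vartheta_j$. The set $I$ and the minor can be kept constant along a subsequence.
\end{proof}

In the towers considered below, bounded rank implies finite generation. Indeed, they are abelian over a number field, so the torsion subgroup is finite by Serre's open image theorem \cite{Ser72}. If its order is $m$, and the rank is attained over a finite layer, then $mQ$ is rational over that layer for every point $Q$ of the tower.

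\subsection{Proof of Theorem B}

Suppose that $\rho\otimes\chi$ occurs for infinitely many $\chi$. We may assume that they all have the same tame part. Apply Proposition \ref{global} to the cyclotomic $\Z_p$-extension of $\Q$, with $W$ the twist of $\rho$ by this tame part. The $\delta_b$ are lines as in Theorem \ref{many}, except that the $\mu_b$ need not be distinct. Number them so that $\mu_1$ corresponds to the simple eigenvalue, and use the same frame for equal lines. In $P$, identify the variables $X_b$ which have the same $\mu_b$. This does not involve $X_1$, so the result is still non-zero by the proposition. This contradicts Theorem \ref{many}.

Now let $F/F_0$ be abelian and unramified above $p$, with $p$ inert in $F_0$. Then $\Ind_F^\Q1$ is a sum of representations $\Ind_{F_0}^\Q\phi$, for characters $\phi$ unramified above $p$. On each of them the characteristic polynomial of Frobenius is $X^{[F_0:\Q]}-\phi(p)$, which has simple roots. So the first assertion applies to every constituent of $\Ind_F^\Q1$, and the rank of $E(F(\mu_{p^n}))$ is bounded.\qed

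\subsection{Proof of Theorem A}

Let $p=\mathfrak p_1\mathfrak p_2$ split in $K$, and put $G=\Gal(\widetilde K/K)$. For a character $\phi$ of $G_K$, let $\phi_1,\phi_2$ be its restrictions to $1+p\Z_p\subset K_{\mathfrak p_b}^\times$. We prove the following more precise statement.

\begin{thm}\label{plane}
Let $\phi_0$ be a finite order character of $G_K$. Among the characters $\phi=\phi_0\vartheta$ which occur in $E(\bar\Q)\otimes\bar\Q$, with $\vartheta$ a finite order character of $G$, all but finitely many satisfy $\phi_2=\phi_1^{\pm1}$.
\end{thm}

\begin{proof}
Suppose that $\vartheta_j$ is a sequence of distinct exceptions. The kernel of $\vartheta_j$ contains an element $g_j\notin G^p$, and we may assume that $g_j\to g$. After passing to a subsequence, either $\vartheta_j(g)$ is constant or its order tends to infinity.

\smallskip\noindent\emph{Case 1: $\vartheta_j(g)$ is constant.}
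Replacing $\phi_0$ by $\phi_0\vartheta_1$, we may assume that the $\vartheta_j$ factor through $G/g^{\Z_p}\simeq\Z_p$. The two local characters are then lines. Their slopes are not both zero, since the inertia groups generate an open subgroup of $G$. Say $s_1\neq0$, and let $P$ be given by Proposition \ref{global}.

If $s_2\neq0$, make $P$ bilinear, multiplying it by a coordinate of $X_2$ if necessary. Theorem \ref{two} then gives $\phi_2=\phi_1^{\pm1}$ along the whole line, a contradiction.

If $s_2=0$, we may use \eqref{CC} for $\delta_2$ with $\chi$ and $n$ fixed. By Lemma \ref{bounded}, along a subsequence $\lambda_{2,j}$ is the specialization of a row vector over $\Lambda$. Substituting this vector in $P$ gives a non-zero linear form over $\Lambda$ which vanishes at all the $\lambda_{1,j}$. This contradicts Lemma \ref{transport} and Corollary \ref{generic}.

\smallskip\noindent\emph{Case 2: the order of $\vartheta_j(g)$ tends to infinity.}
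Let $\Lambda=\cO[[G]]$. We claim that $v(\vartheta_j(f))\to0$ for every $f\in\Lambda\smallsetminus\varpi\Lambda$ (compare \cite{Mon}). Write $f\equiv(g-1)^mf_1$ modulo $\varpi$, where $f_1$ has finite order $n$ in the discrete valuation ring $\Lambda/(\varpi,g-1)$. For large $j$, $f_1$ also has order $n$ in $\Lambda/(\varpi,g_j-1)$. So the valuations of $\vartheta_j(f_1)$ and of $\vartheta_j(g)-1$ both tend to $0$, which proves the claim. Thus Proposition \ref{global} applies, and gives a non-zero matrix $\Phi$ over $\Lambda$ with $\lambda_{1,j}\Phi(\vartheta_j)\lambda_{2,j}^{\mathsf t}=0$.

By the claim, $(\vartheta_j)_j$ embeds $\Lambda$ in $\mathbf C$ isometrically for the $\varpi$-adic norm. The closure $\Omega$ of its fraction field is discretely valued, with residue field $\mathrm{Frac}(\Lambda/\varpi)$. The decomposition groups above $p$ are open in $G$, so the two maps $\cO[[T,U]]\to\Lambda$ given by $\delta_1,\delta_2$ are injective modulo $\varpi$. Write $T_1,T_2$ for the images of $T$. The entries of $A_b$ are bounded on some region $0<v(T)\leq r$, $|U|<1$. Hence they are limits of elements of $\cO[[T,U]][1/pT]$, both $p$-adically and uniformly on $0<v(T)\leq r/2$. It follows that $A_b$ defines an element of $\GL_2(\Omega)$.

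Let $D_b=\Omega\otimes D^\dagger$, formed by means of $T_b$. We view $\Theta=A_1\Phi A_2^{\mathsf t}$ as a non-zero element of $D_1\otimes_\Omega D_2$. By Lemma \ref{ultra}, it becomes an element of $\Omega^{\nr}\otimes V\otimes V$. By \eqref{lambda}, it is killed by the tensor product of linear forms with kernels $g'\fh$ and $g''\fh$, for some $g',g''\in\GL(V)$. By \eqref{transc}, the tensor $(g'\otimes g'')^{-1}\Theta$ is alternating. So $\Theta$ is a multiple of a non-degenerate tensor in $V\otimes V$.

The group $\Gal(\Omega^{\nr}/\Omega)$ fixes $\Theta$. It acts on the two copies of $V$ through representations $\rho_1,\rho_2$, where $\rho_b$ is pulled back from the absolute Galois group of the field of norms $\F_p((T_b))$. We conclude that the projectivizations of $\rho_1$ and $\rho_2$ cut out the same extension of $\mathrm{Frac}(\Lambda/\varpi)$.

Consider the height one prime of $\Lambda/\varpi$ containing $T_1$. It does not contain $T_2$, so $\rho_2$ is unramified there. On the other hand, its valuation extends a multiple of that of $\F_p((T_1))$. By Lemma \ref{open}, the extension of $\F_p((T_1))$ cut out by $\PP(V)$ has infinite ramification index. So the projectivization of $\rho_1$ is ramified at this prime, a contradiction.
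\end{proof}

\begin{proof}[Proof of Theorem A]
A $\Z_p$-extension of $K$ is determined by the ratio $(s_1:s_2)$ of its slopes. This is $(1:1)$ for the cyclotomic extension and $(1:-1)$ for the anticyclotomic one. In any other, only finitely many characters satisfy $\phi_2=\phi_1^{\pm1}$, so the rank is bounded by Theorem \ref{plane}. In the cyclotomic extension it is bounded by \cite{Kato,Roh}, or by Theorem B applied to the two characters of $\Gal(K/\Q)$. This proves (1).

If $p\nmid h_K$, then $G$ is the product of its two inertia groups. So a character of $G$ with $\phi_2=\phi_1^{\pm1}$ is cyclotomic or anticyclotomic, and (2) follows.

For (3) we combine (2) with known results on $K^{\ac}$. All the twists of $E/K$ by characters $\phi$ of $\Gal(K^{\ac}/K)$ have root number $\varepsilon(E/K)$. By Cornut--Vatsal \cite{CV}, for every large $n$ there is $\phi$ of order $p^n$ such that $L(E/K,\phi,1)\neq0$ if the sign is $+1$, and such that a Heegner point has non-zero $\phi$-component if the sign is $-1$. By Nekov\'a\v r's theorems \cite{Nek12,Nek07}, the multiplicity of $\phi$ in the Mordell--Weil group is then $0$ and $1$ respectively. The same conclusions hold for all characters of order $p^n$, since they are conjugate over $\Q$.
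\end{proof}

Letting $\phi_0$ vary in Theorem \ref{plane}, we also obtain:

\begin{corol}
Let $F/K$ be any finite abelian extension, for instance a ring class field. Then $E(FK_\infty)$ is finitely generated for every $\Z_p$-extension $K_\infty/K$ other than the cyclotomic and the anticyclotomic ones.
\end{corol}

\subsection{Final remarks}

Our results concern Mordell--Weil groups and not Selmer groups, because Lemma \ref{baker} applies only to points. The hypotheses on the splitting of $p$ serve two purposes. They make the local towers abelian over $\Q_p$, so that cyclotomic $(\varphi,\Gamma)$-modules suffice. They also provide one local character which is different from all the others. This second requirement is intrinsic to the method: if $p$ splits completely in $F$, the Bloch--Kato lines at the places above $p$ in the cyclotomic tower all coincide. Similarly, Tate duality relates the Bloch--Kato lines of $\delta$ and $\delta^{-1}$, and it is this relation that leaves room for Heegner points in $K^{\ac}$. Theorems \ref{two} and \ref{many} suggest that there are no other relations.

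\begin{conjecture}
Let $\delta_1,\dots,\delta_d$ be lines of non-zero slope such that $\delta_b\neq\delta_{b'}^{\pm1}$ for $b\neq b'$. Then a non-zero multihomogeneous polynomial over $\cO[[Z-1]]$ vanishes at $(\zeta;\lambda(\delta_1(\zeta)),\dots,\lambda(\delta_d(\zeta)))$ for only finitely many $\zeta\in\mu_{p^\infty}$.
\end{conjecture}

\end{document}
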